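\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\epsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title[Conformal dimension of graphs]{On the conformal dimension of Weierstrass and fractional Brownian graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

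\begin{abstract}
We prove that the graph of the Weierstrass function $\sum a^n\cos(2\pi b^nx)$ has conformal dimension $2+\log_ba$ for every integer $b\ge2$ and every $a\in(1/b,1)$. Thus no quasisymmetric map lowers its Hausdorff dimension. The same holds when the cosine is replaced by any real analytic periodic function for which the sum is not Lipschitz. We also prove that the graph of fractional Brownian motion is almost surely minimal for conformal dimension for every Hurst index $\alpha$, as are the graphs of fractional Brownian fields $\R^N\to\R^d$ with $\alpha d<N$. Both results follow from one criterion, which concerns the time that a graph spends in neighboring squares of a column.
\end{abstract}

\maketitle

\section{Introduction}

How much of the roughness of a fractal graph can be removed by a deformation of bounded distortion? The question is made precise by the {\bf conformal dimension} $\dim_CX$ of a metric space $X$, which goes back to Pansu \cite{Pansu}. It is the infimum of the Hausdorff dimensions of the quasisymmetric images of $X$, and $X$ is called {\bf minimal} if $\dim_CX=\dim_HX$. The usual way to prove minimality is to find a large family of rectifiable curves in $X$; see \cite{Tyson,BT,MT}. The graph of a nowhere differentiable function contains no such curves.

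Binder, Hakobyan and Li \cite{BHL} nevertheless proved that the graph of one-dimensional Brownian motion is almost surely minimal. They replaced curves by `vertical' Cantor sets, which they weighed by means of Brownian local time. They also built minimal graphs of every dimension in $[1,2]$, using Bedford--McMullen patterns with uniform fibers, and raised the problem of deciding which graphs of continuous functions are minimal. Romney \cite{Romney} showed that not all are: a graph can have Hausdorff dimension $2$ and conformal dimension $1$.

We settle this problem for two classical families. The first consists of the Weierstrass functions
$$
W^\phi_{a,b}(x):=\sum_{n=0}^\infty a^n\phi(b^nx),\qquad 1/b<a<1,
$$
where $\phi$ is $1$-periodic. For $\phi(x)=\cos(2\pi x)$ these are nowhere differentiable \cite{Hardy}, and Shen \cite{Shen} proved that the graph has Hausdorff dimension $2+\log_ba$ when $b$ is an integer. Ren and Shen \cite{RS} extended the formula to all real analytic $\phi$ for which the sum is not Lipschitz. Non-integer $b$ have recently been treated by Iuzhakov and by Liu; see \cite{Liu}. For the conformal dimension of these graphs we know of no earlier lower bound beyond the topological dimension $1$.

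\begin{theorem}\label{th:W}
Let $b\ge2$ be an integer, let $1/b<a<1$, and let $\phi$ be real analytic and $1$-periodic. If $W=W^\phi_{a,b}$ is not Lipschitz, in particular if $\phi(x)=\cos(2\pi x)$, then the graph of $W$ over any nondegenerate closed interval $U\subset[0,1]$ satisfies
$$
\dim_C\Gr(W;U)=\dim_H\Gr(W;U)=2+\log_ba.
$$
\end{theorem}

The second family consists of the fractional Brownian motions and fields.

\begin{theorem}\label{th:B}
Let $B:\R^N\to\R^d$ be a fractional Brownian field of index $\alpha\in(0,1)$, where $\alpha d<N$. Almost surely, for every nondegenerate closed cube $U\subset[0,1]^N$,
$$
\dim_C\Gr(B;U)=\dim_H\Gr(B;U)=N+d(1-\alpha).
$$
\end{theorem}

The main theorem of \cite{BHL} is the case $N=d=1$, $\alpha=1/2$. For $d=1$ the restriction $\alpha d<N$ is vacuous, so Theorem \ref{th:B} covers all fractional Brownian graphs in the plane and all fractional Brownian surfaces. The two theorems also show that the H\"older exponent is a quasisymmetric invariant of these planar graphs. Indeed, no subarc of one of them embeds quasisymmetrically into another of larger exponent.

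Our starting point is an idea of Chrontsios-Garitsis and Tyson \cite[Section 3]{CT}, who used it to estimate Assouad spectra. Cut a small square into columns. If the columns are not too thin, then a rough graph which enters a column crosses it from top to bottom, and the number of columns crossed is governed by the time that the graph spends in the square. They obtain this picture along one sequence of squares, either by folding the graph or by assumption \cite[Theorem 3.7]{CT}. We use the fact that a fully crossed column resists quasisymmetric compression as a curve does. To pass from covering numbers to Hausdorff dimension, the picture has to recur inside \emph{every} small square of the columns that are used. Definition \ref{def:even} gives a condition on occupation times, called \emph{evenly occupied columns}, which guarantees this.

\begin{theorem}\label{th:criterion}
If $f:[0,1]^N\to\R^d$ has evenly occupied columns with exponent $\alpha$, then for every nondegenerate closed cube $U\subset[0,1]^N$,
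$$
\dim_C\Gr(f;U)=\dim_H\Gr(f;U)=N+d(1-\alpha).
$$
\end{theorem}

The condition concerns all heights. Information about almost every height is of little help here, since a quasisymmetric map of the line can send a set of full measure to a set of small dimension \cite{Tukia}. For fractional Brownian fields the condition follows from moment estimates. For Weierstrass functions it is the main difficulty. We obtain it by magnifying the graph around a given height and proving that every limit is invariant under vertical translations.

Section \ref{sec:background} fixes notation and states the two main results that we quote. Theorem \ref{th:criterion} is proved in Section \ref{sec:columns}. Sections \ref{sec:W} and \ref{sec:B}, which are independent of each other, contain the proofs of Theorems \ref{th:W} and \ref{th:B}.

\section{Background}\label{sec:background}

Distances in Euclidean spaces are taken in the maximum norm unless stated otherwise. We write $A\lesssim A'$ if $A\le CA'$ with $C$ independent of the scales and locations under discussion. Given an integer $b\ge2$, a \emph{scale} is a number $r=b^{-n}$, $n\ge0$, and an \emph{$r$-cube} in $\R^k$ is a half-open cube of the grid $r\Z^k$. The closed cube concentric with $Q$ and three times as large is $3Q$. If $Q=I\times J\subset\R^N\times\R^d$ is an $R$-cube and $r<R$ is a scale, then the \emph{columns} of $Q$ of width $r$ are the sets $I'\times J$, where $I'\subset I$ is an $r$-cube.

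For continuous $f:[0,1]^N\to\R^d$ we put $\Gr(f;U)=\{(x,f(x)):x\in U\}$ and $\osc(f,I)=\diam f(I)$. The time spent by the graph in a Borel set $E$ is
$$
\mu_f(E):=\mathcal L^N\{x\in[0,1]^N:(x,f(x))\in E\}.
$$

A homeomorphism $g:X\to Y$ is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that $d_X(x,x'')\le\tau d_X(x,x')$ implies $d_Y(gx,gx'')\le\eta(\tau)d_Y(gx,gx')$. In particular, if $x\ne x'$ and $E\subset X$ lies within distance $\tau d_X(x,x')$ of $x$, then
\begin{equation}\label{eq:qs}
\diam g(E)\le2\eta(\tau)\,d_Y(gx,gx').
\end{equation}

Let $\Z_b$ be the compact ring of $b$-adic integers. For $a,b,\phi$ as in Theorem \ref{th:W}, $\omega\in\Z_b$ and $h\in\R$, set
\begin{equation}\label{eq:F}
F_\omega(h):=\sum_{k=1}^\infty a^{-k}\Bigl(\phi\Bigl(\frac{\omega+h}{b^k}\Bigr)-\phi\Bigl(\frac{\omega}{b^k}\Bigr)\Bigr),
\end{equation}
where $\omega$ is reduced modulo $b^k$ in the $k$th term. Since $ab>1$ and $\phi$ extends holomorphically to a strip, $F_\omega$ is real analytic. Each of its derivatives of positive order is bounded and continuous on $\Z_b\times\R$. In the notation of \cite{RS} we have $F_\omega'=-Y(\cdot,\omega)$, and the conclusion below is their condition (H).

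\begin{theorem}[{Ren and Shen \cite[Theorem A]{RS}}]\label{th:RS}
If $W^\phi_{a,b}$ is not Lipschitz, then $F'_\omega\not\equiv F'_{\omega'}$ whenever $\omega\ne\omega'$.
\end{theorem}

A \emph{fractional Brownian field} of index $\alpha$ is a continuous centered Gaussian field $B=(B_1,\dots,B_d)$ on $\R^N$ with independent coordinates, $B(0)=0$ and $\E(B_i(x)-B_i(y))^2=\|x-y\|_2^{2\alpha}$. We use its strong local nondeterminism.

\begin{theorem}[{Pitt \cite[Lemma 7.1]{Pitt}}]\label{th:Pitt}
There is $c=c(N,\alpha)>0$ such that, for all $x\in\R^N$ and all finite $S\subset\R^N$,
$$
\Var\bigl(B_1(x)\mid B_1(y),\,y\in S\bigr)\ge c\,\dist(x,S\cup\{0\})^{2\alpha}.
$$
\end{theorem}

\section{Dimensions of graphs with evenly occupied columns}\label{sec:columns}

Given $\alpha\in(0,1)$ with $\alpha d<N$, we write
$$
t:=N-\alpha d>0,\qquad s:=t+d=N+d(1-\alpha).
$$

\begin{definition}\label{def:even}
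A continuous function $f:[0,1]^N\to\R^d$ has \emph{evenly occupied columns with exponent $\alpha$} if there are an integer $b\ge2$ and $\gamma\in(0,1)$ with the following property. For every $\eps>0$, all sufficiently small scales $r$, and all $r$-cubes $I\subset[0,1]^N$ and $J,J'\subset\R^d$:
\begin{itemize}
\item[(C1)] $\osc(f,I)\le r^{\alpha-\eps}$;
\item[(C2)] $\mu_f(I\times J)\le r^{s-\eps}$;
\item[(C3)] if $\mu_f(I\times J)\ge r^{s+\gamma}$ and $\dist(J,J')\le r^{1-\gamma}$, then
$\mu_f(I\times J')\ge r^\eps\mu_f(I\times J)$.
\end{itemize}
\end{definition}

One expects the graph to spend time about $r^s$ in a cube that it meets. Condition (C3) says that if it spends nearly this long in one cube, then it spends almost as long in each cube some way above and below.

\subsection{Trees of full columns}

Let $0<\kappa\le1/2$, and let $r_0>r_1>\cdots$ be scales with
\begin{equation}\label{eq:scales}
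r_n^{1+2\kappa}\le r_{n+1}\le r_n^{1+\kappa},\qquad M_n:=r_n/r_{n+1}\ge4.
\end{equation}
Such a sequence exists for every small enough scale $r_0$, and it satisfies
\begin{equation}\label{eq:M}
r_{n+1}^{-\kappa/2}\le r_n^{-\kappa}\le M_n\le r_{n+1}^{-2\kappa}.
\end{equation}
The next lemma is a discrete length--volume argument, in the spirit of the proofs that $Z\times[0,1]$ is minimal \cite{Tyson,BT} and that carpets with uniform fibers are minimal \cite{BHL}.

\begin{lemma}\label{lem:tree}
Let $X\subset\R^N\times\R^d$ be compact, and for $n\ge0$ let $\cT_n$ be a nonempty family of $r_n$-cubes, each of which meets $X$. Suppose that every $Q\in\cT_n$ has at least $M_n^u$ \emph{full} columns, that is, columns of width $r_{n+1}$ consisting entirely of cubes of $\cT_{n+1}$. If $v:=u-(2N+2d+1)\kappa>0$, then $\dim_CX\ge d+v$.
\end{lemma}

\begin{proof}
Let $g:X\to Y$ be quasisymmetric and put $\rho(Q):=\diam g(X\cap3Q)$. Fix $Q\in\cT_n$ and a full column of $Q$, and write $M=M_n$. The column is the union of $M^{d-1}$ stacks $Q_1,\dots,Q_M$ of consecutive cubes in the last coordinate direction. In a given stack choose $x_i\in X\cap Q_i$. Then $x_{i+1}\in3Q_i$ and $|x_1-x_M|\ge r_n/2$, so by \eqref{eq:qs}
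$$
0<\rho(Q)\le2\eta(4)\,d_Y(gx_1,gx_M)\le2\eta(4)\sum_{i=1}^M\rho(Q_i).
$$
Apply H\"older's inequality in each stack and add the results. With $c=(2\eta(4))^{-d}$ this gives $\sum\rho(Q')^d\ge c\rho(Q)^d$, where $Q'$ runs through the column. Discard the cubes with $\rho(Q')^d<\frac c2M^{-d}\rho(Q)^d$. The sum over the retained cubes is still at least $\frac c2\rho(Q)^d$.

We now choose a random nested sequence of cubes, starting from a fixed member of $\cT_0$. Given the current cube, pick one of its full columns uniformly, and then pick a retained cube $Q'$ of that column with probability proportional to $\rho(Q')^d$. The sequence converges to a point of $X$, whose law we call $\nu$. Let $p(Q)$ be the probability that the $r_n$-cube $Q$ is chosen. If $p(Q)>0$, then multiplying the one-step bounds gives
\begin{equation}\label{eq:p}
p(Q)\le C^{n+1}r_n^u\rho(Q)^d,\qquad r_n\le C^{n+1}\rho(Q),
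\end{equation}
with $C$ independent of $n$ and $Q$. Also $p(Q)\le(r_n/r_0)^u$, so $\nu$ has no atoms.

Let $E\subset X$ be a Borel set with $r_n\le\diam E<r_{n-1}$. By \eqref{eq:M}, the number of $r_n$-cubes whose closure meets $E$ is $\lesssim r_n^{-2\kappa(N+d)}$. For such a cube $Q$ take $x\in E\cap\overline Q$ and $x'\in E$ with $|x-x'|\ge r_n/3$. Then \eqref{eq:qs} gives $\rho(Q)\le2\eta(6)\diam g(E)$. Hence, by \eqref{eq:p},
$$
\nu(E)\lesssim C^{(n+1)(1+v)}r_n^{\kappa}\,(\diam g(E))^{d+v}\lesssim(\diam g(E))^{d+v},
$$
because $r_n\le r_0^{(1+\kappa)^n}$. The mass distribution principle, applied to $g_*\nu$, yields $\dim_HY\ge d+v$.
\end{proof}

\subsection{Proof of Theorem \ref{th:criterion}}

Write $\mu=\mu_f$ and $X=\Gr(f;U)$. By (C1), the number of $r$-cubes over $[0,1)^N$ which meet the graph is at most
\begin{equation}\label{eq:count}
r^{-N}(r^{\alpha-\eps-1}+2)^d\lesssim r^{-s-d\eps}.
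\end{equation}
As $\eps$ is arbitrary, $\dim_CX\le\dim_HX\le s$.

For the lower bound fix a small $\kappa>0$ with $2\kappa\le\min\{\gamma,1-\alpha\}$, and put $\eps=\kappa^3/(4d+8)$. Take scales as in \eqref{eq:scales}, with $r_0$ small. Let $\cT_n$ consist of the $r_n$-cubes $Q=I\times J$ with $I\subset U$ and
$$
\mu(Q)\ge r_n^{s+\kappa^2}.
$$
These cubes meet $X$. Since $d\eps<\kappa^2$, \eqref{eq:count} and the pigeonhole principle show that $\cT_0\neq\emptyset$.

Let $Q=I\times J\in\cT_n$ and write $R=r_n$, $r=r_{n+1}$, $M=M_n$. By \eqref{eq:M}, $R\le r^{1-2\kappa}\le\min\{r^\alpha,r^{1-\gamma}\}$. If the column $I'\times J$ meets the graph, then by (C1) the set $f(I')$ lies in the $r^{\alpha-\eps}$-neighborhood of $J$. This neighborhood is covered by $\lesssim(r^{\alpha-\eps}/R)^d$ cubes of the grid of side $R$. Each such column thus accounts for time $r^N$ spent in those cubes. By (C2) at scale $R$, the number of columns of $Q$ meeting the graph is
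$$
\lesssim r^{-N}(r^{\alpha-\eps}/R)^dR^{s-\eps}\le M^tr^{-(d+1)\eps}.
$$

Call a column \emph{rich} if one of its $r$-cubes has measure at least $r^{s+\kappa^2-\eps}$. By (C3), every cube of a rich column belongs to $\cT_{n+1}$, so rich columns are full. The remaining columns have total measure
$$
\lesssim M^tr^{-(d+1)\eps}\cdot M^dr^{s+\kappa^2-\eps}=R^{s+\kappa^2}M^{-\kappa^2}r^{-(d+2)\eps}\le R^{s+\kappa^2}r^{\kappa^3/4}.
$$
For small $r_0$ the rich columns therefore carry at least $\frac12R^{s+\kappa^2}$. Each carries at most $M^dr^{s-\eps}$ by (C2). Using \eqref{eq:M} once more, we find that their number is at least
$$
\tfrac12M^tR^{\kappa^2}r^\eps\ge M^{t-2\kappa}.
$$
Lemma \ref{lem:tree} gives $\dim_CX\ge s-(2N+2d+3)\kappa$, and we let $\kappa\to0$. \qed

\section{Dimensions of Weierstrass graphs}\label{sec:W}

Throughout this section $W$ is as in Theorem \ref{th:W}, $\alpha=-\log_ba$, and logarithms are to base $b$. Fix $C_0$ such that $|W(x)-W(x')|\le C_0|x-x'|^\alpha$ on $\R$. The letter $I$ denotes a $b$-adic subinterval of $[0,1)$, with length $|I|$ and left endpoint $x_I$. We write $\mu_I(J):=\mu_W(I\times J)$.

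\subsection{Active intervals and increments}

Put $\Lambda=C_0/(1-a)$, and call $I$ \emph{$y$-active} if $|W(x_I)-y|\le\Lambda|I|^\alpha$. Since $C_0+a\Lambda=\Lambda$, the parent of a $y$-active interval is $y$-active. Let $\cN_n$ be the maximum, over all $I$ and $y$, of the number of $y$-active subintervals of $I$ of length $b^{-n}|I|$. Then $\cN_{m+n}\le\cN_m\cN_n$, so
$$
A:=\lim_{n\to\infty}\frac{\log\cN_n}{n}
$$
exists and $\cN_n\ge b^{An}$. As $W$ is bounded, the pigeonhole principle gives $\cN_n\gtrsim(ab)^n$. Hence $1-\alpha\le A\le1$. Counts of this kind, with an exponent below $1$, were used by Chrontsios-Garitsis \cite{CG} to bound the Assouad dimension of the graph. We will need the exact value $A=1-\alpha$.

The functions \eqref{eq:F} describe the increments of $W$ on fine grids. By periodicity of $\phi$, for integers $i,h$ and $n\ge0$,
\begin{equation}\label{eq:approx}
a^{-n}\Bigl(W\Bigl(\frac{i+h}{b^n}\Bigr)-W\Bigl(\frac i{b^n}\Bigr)\Bigr)=F_i(h)+O\bigl(|h|(ab)^{-n}\bigr).
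\end{equation}
Letting $n\to\infty$ and $i\to\omega$ shows that $|F_\omega(h)|\le C_0|h|^\alpha$ for $h\in\Z$. Since $F_\omega(h+h')=F_\omega(h)+F_{\omega+h}(h')$ for $h\in\Z$, the maps
$$
T^h(\omega,z):=(\omega+h,\,z+F_\omega(h)),\qquad h\in\Z,
$$
are the iterates of a homeomorphism $T$ of $\Z_b\times\R$.

We next describe how two nearby orbits of $T$ separate. By Theorem \ref{th:RS}, analyticity and compactness, there are an integer $D\ge1$ and $c>0$ such that
\begin{equation}\label{eq:jets}
\max_{1\le j\le D}|F^{(j)}_{v'}(x)-F_{v}^{(j)}(x)|\ge c\qquad\text{for }x\in[0,1],\quad v\not\equiv v'\ (\mathrm{mod}\ b).
\end{equation}
A separation property derived from (H) and analyticity is also used in \cite{RS}. For $\omega,\omega'\in\Z_b$ write $\Delta=F_{\omega'}-F_\omega$, and define the pseudometrics
$$
\rho_m(\omega,\omega'):=\max_{1\le j\le D}b^{jm}|\Delta^{(j)}(0)|/j!,\qquad m\ge0.
$$
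Then $\rho_{m+1}\le b^D\rho_m$. Each $\rho_m$ is induced by a bounded map of $\Z_b$ into $\R^D$. Subdividing a box in $\R^D$ shows that a set of $\rho_m$-diameter at most $\sigma$ is a union of at most $b^{D^2}$ sets of $\rho_{m+1}$-diameter at most $\sigma$.

\begin{lemma}\label{lem:drift}
If $m$ is sufficiently large and $\rho_m(\omega,\omega')\le1$, then $\omega\equiv\omega'\pmod{b^m}$ and
$$
|\Delta(b^m\tau)-q(\tau)|\lesssim b^{-\alpha m/D}\qquad\text{for }|\tau|\le1,
$$
where $q$ is a polynomial of degree at most $D$, with $q(0)=0$, whose largest coefficient has modulus $\rho_m(\omega,\omega')$.
\end{lemma}

\begin{proof}
We may assume $\omega\ne\omega'$. Write $\omega=i+b^kv$ and $\omega'=i+b^kv'$ with $0\le i<b^k$ and $v\not\equiv v'\pmod b$. The first $k$ terms of \eqref{eq:F} cancel in $\Delta$, so
$$
\Delta(h)=a^{-k}\bigl(G((i+h)/b^k)-G(i/b^k)\bigr),\qquad G=F_{v'}-F_v.
$$
If $k\le m$, then \eqref{eq:jets} gives $\rho_m\gtrsim a^{-k}b^{m-k}\ge a^{-m}$, which is impossible for large $m$. So $k>m$, and \eqref{eq:jets} gives
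$$
1\ge\rho_m\gtrsim a^{-k}b^{D(m-k)}\ge b^{\alpha m}b^{D(m-k)}.
$$
Let $q$ be the Taylor polynomial of degree $D$ of $\Delta(b^m\tau)$ at $0$. The remainder is $\lesssim a^{-k}b^{(D+1)(m-k)}\lesssim b^{m-k}\lesssim b^{-\alpha m/D}$.
\end{proof}

\subsection{Invariant measures of slow growth}

The following proposition is the main step. Its proof adapts Ratner's shearing argument \cite{Ratner}. Related results on vertical translates of infinite invariant measures for skew products are due to Aaronson, Nakada, Sarig and Solomyak \cite{ANSS} and to Sarig \cite{Sarig}. The need to find a shearing time at which returns are well spread out is familiar from the work of Lindenstrauss \cite{Lind}. Here we meet it by exploiting the extremality of $A$.

\begin{proposition}\label{prop:rigid}
There is $\beta$ with $(1-A)/\alpha<\beta<1/\alpha$ such that every $T$-invariant Radon measure $\theta$ on $\Z_b\times\R$ satisfying
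\begin{equation}\label{eq:growth}
\theta\{|z|\le R\}\lesssim R^\beta,\qquad R\ge1,
\end{equation}
is invariant under all translations of the coordinate $z$.
\end{proposition}

\begin{proof}
Since $A>0$, we can fix $c_1\in(0,1)$ such that
\begin{equation}\label{eq:c1}
b^{D^2c_1n}\sum_{j\le c_1n}\binom nj\le b^{An/4}\qquad\text{for large }n.
\end{equation}
Put $A'=(1-c_1/40)A$ and $\beta=(1-A')/\alpha$. Suppose that $\theta$ is a counterexample.

\smallskip\noindent
\emph{Step 1: reductions.} Let $\chi(z)=e^{-|z|}$. Convolution with $\chi$ in the variable $z$ preserves $T$-invariance and \eqref{eq:growth}. The convolved measure is still a counterexample, because $\chi-\chi''=2\delta_0$. After disintegrating over $\Z_b$, we may therefore assume that
$$
d\theta=p(\omega,z)\,d\pi(\omega)\,dz,
$$
where $\pi$ is finite, $p(\omega,\cdot)$ is positive and continuous, and $p(\omega,0)=1$. By $T$-invariance and uniqueness of disintegration, $\pi$ is quasi-invariant under $\omega\mapsto\omega+1$, and for almost every $\omega$
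\begin{equation}\label{eq:equiv}
p(\omega+h,z+F_\omega(h))=p(\omega+h,F_\omega(h))\,p(\omega,z),\qquad h\in\Z,\ z\in\R.
\end{equation}
By \eqref{eq:growth}, $\int p(\omega,z)(1+|z|)^{-\beta-1}dz<\infty$ for almost every $\omega$. We restrict attention to a Borel set of full measure, invariant under $\omega\mapsto\omega\pm1$, on which both statements hold.

The function $p(\omega,\cdot)$ is nonconstant for a set of $\omega$ of positive measure. Hence for some $\zeta\in(0,1)$ the Borel set $Y$ of those $\omega$ for which $p(\omega,\cdot)$ has no period in $(0,\zeta]$ has positive measure. By \eqref{eq:equiv}, $Y\times\R$ is $T$-invariant. We restrict $\theta$ to this set and normalize it so that $P:=\chi\theta$ is a probability measure. Note that
\begin{equation}\label{eq:noperiod}
p(\omega,\cdot+u)\text{ is not a multiple of }p(\omega,\cdot)\qquad\text{if }\omega\in Y,\ 0<|u|\le\zeta.
\end{equation}
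Indeed, the factor $1$ is excluded by the definition of $Y$, and any other factor would force exponential growth in one direction.

For $m\ge0$, the \emph{$m$-blocks} are the sets $\{T^hx:0\le h<b^m\}$ with $x\in\Omega_m:=b^m\Z_b\times\R$. They partition $\Z_b\times\R$, and each $(m+1)$-block is a union of $b$ of them. By invariance, $\int g\,d\theta=\int_{\Omega_m}\sum_{0\le h<b^m}g\circ T^h\,d\theta$ for Borel $g\ge0$. So the conditional measure of $P$ on a block gives its points weights proportional to $\chi(z)$.

Apply Lusin's theorem to the map $\omega\mapsto p(\omega,\cdot)\in C(\R)$, where $C(\R)$ has the topology of locally uniform convergence. We obtain a compact set $K\subset Y$ on which this map is continuous, and $R\ge1$, such that $E:=K\times[-R,R]$ has $P(E)>1-10^{-4}$. Let $E_1$ consist of the points of $E$ all of whose blocks give $E$ conditional probability at least $1-10^{-3}$. The maximal inequality for reverse martingales gives $P(E_1)\ge0.9$.

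\smallskip\noindent
\emph{Step 2: most blocks are spread out.} Let $L$ be a large integer. For $m\ge L$, call an $m$-block \emph{concentrated} if some $2D$ of its $(m-L)$-blocks carry at least half of its conditional measure, and \emph{spread} otherwise. Let $P_m$ be the probability that the $m$-block of a point is concentrated. We claim that $L$ can be fixed so that
\begin{equation}\label{eq:spread}
\limsup_{n\to\infty}\frac1n\sum_{m=L}^nP_m<\frac{c_1}{10}.
\end{equation}

Let $w_m(x)$ be the conditional probability of $x$ in its $m$-block, and put $H_m=-\int\log w_m\,dP$. Let $\chi_m(x)$ be the maximum of $\chi$ on that block. Then $\chi_m(\omega,z)\le\min\{1,\exp(C_0b^{\alpha m}-|z|)\}$, so by \eqref{eq:growth}
$$
\int w_m\,dP\le\int_{\Omega_m}\chi_m\,d\theta=b^{-m}\int\chi_m\,d\theta\lesssim b^{-m+\alpha\beta m}=b^{-A'm}.
$$
Jensen's inequality gives $H_m\ge A'm-O(1)$.

Next we show that, for large $m$, at most $\cN_L$ of the $(m-L)$-blocks in any $m$-block meet $\{|z|\le m\}$. Let $(\omega,z)\in\Omega_m$ be the first point of the $m$-block. If the $j$th sub-block meets this strip, where $0\le j<b^L$, then
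$$
|z+F_\omega(jb^{m-L})|\le m+C_0a^{L-m}<\Lambda a^{L-m}.
$$
Take $n$ very large, let $i\in[0,b^n)$ be the residue of $\omega$ modulo $b^n$, and put $y=W(i/b^n)-a^nz$. By \eqref{eq:approx}, for each such $j$ the interval of length $b^{m-L-n}$ starting at $(i+jb^{m-L})/b^n$ is $y$-active. These intervals lie in one $b$-adic interval of length $b^{m-n}$, so there are at most $\cN_L$ of them.

By the chain rule, $H_m-H_{m-L}$ is the mean entropy of the choice of an $(m-L)$-block within an $m$-block. Sort the sub-blocks into three groups: the $2D$ heaviest ones, if the block is concentrated; the others which meet $\{|z|\le m\}$; and the rest. The first group has total probability at least $P_m/2$, and the last has probability at most $P\{|z|>m\}$. Therefore
$$
H_m-H_{m-L}\le\log(6D)+(1-P_m/2)\log\cN_L+o(1)\qquad(m\to\infty).
$$
The sum of the left sides over $L\le m\le n$ is at least $LA'n-O(1)$. So the upper limit in \eqref{eq:spread} is at most
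$$
2\,\frac{\log\cN_L+\log(6D)-LA'}{\log\cN_L}.
$$
As $L\to\infty$ this tends to $2(A-A')/A=c_1/20$, which proves the claim.

\smallskip\noindent
\emph{Step 3: pairs that separate on a spread block.} Put $\sigma=\zeta/D$. We claim that for arbitrarily large $m$ there are $(\omega,z),(\omega',z')\in E_1$ such that the $m$-block of $(\omega,z)$ is spread and
\begin{equation}\label{eq:pair}
|z-z'|\le1,\qquad\rho_m(\omega,\omega')\le\sigma<\rho_{m+1}(\omega,\omega').
\end{equation}

Suppose that there is no such pair for $m\ge m_0$, where $m_0\ge L$. Let $n$ be large, and let $S(x)$ be the set of $m\in[L,n]$ for which the $m$-block of $x$ is concentrated. By \eqref{eq:spread} and Markov's inequality, the set
$$
E_2:=\{x\in E_1:\#S(x)\le c_1n\}
$$
has $P(E_2)\ge0.8$. Partition $E_2$ according to the value $S$ of $S(x)$. Split each part into a number of pieces, bounded independently of $n$, which have $\rho_{m_0}$-diameter at most $\sigma$ and on which $z$ varies by at most $1$.

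Now refine successively for $m=m_0,\dots,n-1$. Consider a piece of $\rho_m$-diameter at most $\sigma$. If $m\notin S$, then by our assumption its $\rho_{m+1}$-diameter is also at most $\sigma$. If $m\in S$, we split it into at most $b^{D^2}$ pieces with that property. By \eqref{eq:c1} we end with $\lesssim b^{An/4}$ pieces of $\rho_n$-diameter at most $\sigma$.

By Lemma \ref{lem:drift}, each final piece lies in a set $(i+b^n\Z_b)\times[-R,R]$. The images of this set under $T^h$, $0\le h<b^n$, are disjoint and lie in $\{|z|\le R+C_0b^{\alpha n}\}$. Its $\theta$-measure is therefore $\lesssim b^{-A'n}$. Since $P\le\theta$ and $A'>A/2$, we get $P(E_2)\lesssim b^{-An/4}$, a contradiction for large $n$.

\smallskip\noindent
\emph{Step 4: shearing.} Take a pair from Step 3 with $m$ large, and let $q$ be as in Lemma \ref{lem:drift}. The largest coefficient of $q$ has modulus between $b^{-D}\sigma$ and $\sigma$. So $|q|\le\zeta$ on $[-1,1]$. Moreover, there is $\delta=\delta(b,D,L,\sigma)>0$ such that $\{\tau\in[-1,1]:|q(\tau)|\le\delta\}$ consists of at most $D$ intervals, each shorter than $b^{-L}$.

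Since $\omega\equiv\omega'\pmod{b^m}$, the two $m$-blocks are $\{T^h(\omega,z)\}$ and $\{T^h(\omega',z')\}$, with $h$ running through the same interval of integers in $(-b^m,b^m)$. Choose $h$ according to the conditional measure on the first block. The values with $|q(h/b^m)|\le\delta$ lie in at most $2D$ sub-blocks. As the block is spread, they have probability less than $1/2$.

Corresponding points of the two blocks differ in height by $|z'-z+\Delta(h)|\le2$. The two conditional measures thus agree up to a factor $e^4<55$. By the definition of $E_1$, the probability that $T^h(\omega,z)$ or $T^h(\omega',z')$ is outside $E$ is at most $56\cdot10^{-3}$. Hence there is $h$ such that
$$
\omega,\ \omega',\ \omega+h,\ \omega'+h\in K,\qquad|F_\omega(h)|\le2R,\qquad\delta<|q(h/b^m)|\le\zeta.
$$

Let $m\to\infty$ along a subsequence on which all these quantities converge. Then $\omega$ and $\omega'$ have a common limit $\omega_1\in K$, and $\omega+h$ and $\omega'+h$ have a common limit $\omega_2\in K$. Also $F_\omega(h)\to z_0$ and, by Lemma \ref{lem:drift}, $F_{\omega'}(h)\to z_0+u$ with $\delta\le|u|\le\zeta$. Pass to the limit in \eqref{eq:equiv} for $\omega$ and for $\omega'$. We find that $p(\omega_2,\cdot+z_0)$ and $p(\omega_2,\cdot+z_0+u)$ are both positive multiples of $p(\omega_1,\cdot)$. This contradicts \eqref{eq:noperiod}.
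\end{proof}

\subsection{Occupation times}

Proposition \ref{prop:rigid} remains true if $\beta$ is decreased within the stated range. We fix $\beta$, taking $\beta<1$ in case $A>1-\alpha$. For $y\in\R$ and $r>0$ put
$$
\Theta_{I,y}(r):=\frac{\mu_I([y-r,y+r])}{|I|^{1-\alpha\beta}r^\beta}\le\Bigl(\frac{|I|^\alpha}r\Bigr)^\beta.
$$
This function of $r$ is upper semicontinuous and tends to $0$ at infinity. It therefore attains a maximum on each ray $[r,\infty)$.

\begin{lemma}\label{lem:blowup}
Consider a sequence of triples $(I,y,r)$ along which $\Theta_{I,y}(r)\to\infty$, and suppose that $\Theta_{I,y}(r')\le\Theta_{I,y}(r)$ for all $r'\ge r$. Then the measures
$$
\nu(E):=\frac{\mu_I(y+rE)}{\mu_I([y-r,y+r])}
$$
converge vaguely to $\frac12\mathcal L^1$.
\end{lemma}

\begin{proof}
We have $\nu([-R,R])\le R^\beta$ for $R\ge1$, so it suffices to identify a subsequential limit $\nu_\infty$. Note that $r/|I|^\alpha\to0$. Fix $\delta\in(0,1)$, and for each triple choose $n$ with $a\delta r<a^n\le\delta r$. Then $b^n|I|\to\infty$ and
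$$
Z:=b^n\mu_I([y-r,y+r])\ge\Theta_{I,y}(r)\,(b^n|I|)^{1-\alpha\beta}\to\infty.
$$
Let $\theta$ be the measure on $\Z_b\times\R$ with an atom of mass $1/Z$ at each point
$$
\bigl(i,\ a^{-n}(W(i/b^n)-y)\bigr),\qquad i\in\Z,\quad i/b^n\in I.
$$
Its image under $(\omega,z)\mapsto(a^n/r)z$ is obtained from $\nu$ by moving mass a distance at most $C_0\delta$. Thus \eqref{eq:growth} holds uniformly along the sequence. Passing to a subsequence, we may assume that $a^n/r$ converges and that $\theta$ converges vaguely to a measure $\theta_\infty$ satisfying \eqref{eq:growth}.

By \eqref{eq:approx}, $T$ moves each atom except the last to within $O((ab)^{-n})$ of the next one. The two end atoms have mass tending to $0$. So $\theta_\infty$ is $T$-invariant, and by Proposition \ref{prop:rigid} its projection to $\R$ is a multiple of $\mathcal L^1$. Consequently there is $c_\delta\ge0$ with
$$
c_\delta(|J|-2C_0\delta)\le\nu_\infty(J)\le c_\delta(|J|+2C_0\delta)
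$$
for all bounded intervals $J$. Letting $\delta\to0$ shows that $\nu_\infty$ is a multiple of $\mathcal L^1$. In particular it does not charge $\pm1$, so $\nu_\infty([-1,1])=1$.
\end{proof}

\begin{proposition}\label{prop:flat}
We have $A=1-\alpha$, and hence $\beta>1$. Moreover, for each $\delta>0$ there is $C_\delta$ with the following property. If $J$ is a nondegenerate bounded interval with
\begin{equation}\label{eq:heavy}
\mu_I(J)\ge C_\delta|I|^{1-\alpha\beta}|J|^\beta,
\end{equation}
then each half of $J$ has $\mu_I$-measure between $\frac{1-\delta}2\mu_I(J)$ and $\frac{1+\delta}2\mu_I(J)$.
\end{proposition}

\begin{proof}
Suppose that $A>1-\alpha$, so that $\beta<1$. For each $n$ choose $I$ and $y$ such that $I$ has at least $b^{An}$ $y$-active subintervals of length $b^{-n}|I|$. The function $W$ maps them into $[y-r_*,y+r_*]$, where $r_*=2\Lambda a^n|I|^\alpha$. Hence
$$
\Theta_{I,y}(r_*)\gtrsim b^{(A-1+\alpha\beta)n}\to\infty.
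$$
Let $r$ maximize $\Theta_{I,y}$ on $[r_*,\infty)$. By Lemma \ref{lem:blowup}, $\Theta_{I,y}(2r)/\Theta_{I,y}(r)\to2^{1-\beta}>1$, contrary to the choice of $r$. So $A=1-\alpha$ and $\beta>(1-A)/\alpha=1$.

If the second assertion fails for some $\delta$, there is a sequence of counterexamples $(I,J)$ with $\Theta_{I,y}(r_*)\to\infty$, where $y$ and $r_*$ are now the center and radius of $J$. Again let $r$ maximize $\Theta_{I,y}$ on $[r_*,\infty)$. This time Lemma \ref{lem:blowup} gives $\Theta_{I,y}(r/2)/\Theta_{I,y}(r)\to2^{\beta-1}>1$. So eventually $r/2<r_*\le r$. The same lemma now shows that the proportion of $\mu_I(J)$ in each half of $J$ tends to $1/2$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{th:W}}

We verify Definition \ref{def:even} with $N=d=1$, $s=2-\alpha$ and
$$
\gamma:=\frac{(\beta-1)(1-\alpha)}{\beta+4}.
$$
Condition (C1) follows from H\"older continuity. Let $I,J,J'$ be $b$-adic intervals of small length $r$.

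For (C2), fix $y\in J$ and let $n$ be the largest integer with $(\Lambda-C_0)a^nr^\alpha\ge r$. Every $b$-adic subinterval of $I$ of length $b^{-n}r$ whose image meets $J$ is $y$-active. Since $A=1-\alpha$ and $a^n$ is comparable to $r^{1-\alpha}$,
$$
\mu_I(J)\le\cN_nb^{-n}r=a^{(1+o(1))n}r=r^{s+o(1)},
$$
uniformly in $I$ and $J$.

For (C3), assume that $\mu_I(J)\ge r^{s+\gamma}$ and $\dist(J,J')\le r^{1-\gamma}$. Choose $j$ with $3r^{-\gamma}\le2^j<6r^{-\gamma}$, and let $J_0\supset J\cup J'$ be a union of $2^j$ consecutive $b$-adic intervals of length $r$. Fix $\delta\le1/2$. For any subinterval of $J_0$, the right side of \eqref{eq:heavy} is at most
$$
C_\delta r^{1-\alpha\beta}(6r^{1-\gamma})^\beta=6^\beta C_\delta r^{s+4\gamma}.
$$
For small $r$ this is less than $r^{s+3\gamma}/36\le4^{-j}\mu_I(J_0)$. Bisect $J_0$ repeatedly. By induction on $i\le j$, every interval obtained after $i$ bisections has measure at least $4^{-i}\mu_I(J_0)$, so Proposition \ref{prop:flat} applies to it. Both $J$ and $J'$ appear after $j$ bisections. Therefore
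$$
\frac{\mu_I(J')}{\mu_I(J)}\ge\Bigl(\frac{1-\delta}{1+\delta}\Bigr)^j\ge r^\eps,
$$
provided that $\delta$ is small in terms of $\eps$, and $r$ is small in terms of $\delta$. Theorem \ref{th:criterion} completes the proof. \qed

\begin{remark}
The argument does not use the known value of $\dim_H\Gr(W;U)$. The only input from \cite{RS} is Theorem \ref{th:RS}.
\end{remark}

Integrality of $b$ is essential for \eqref{eq:approx}, and analyticity of $\phi$ is used in \eqref{eq:jets}. Our proof therefore leaves the following cases open.

\begin{question}
Is the Weierstrass graph minimal when $b$ is not an integer? For which $a$ and $b$ is the Takagi graph, given by $\phi(x)=\dist(x,\Z)$, minimal?
\end{question}

\section{Dimensions of fractional Brownian graphs}\label{sec:B}

The estimates in this section follow the moment method for Gaussian local times of Berman \cite{Berman}, Pitt \cite{Pitt} and Xiao \cite{Xiao}. We prove them in the form required by Definition \ref{def:even}.

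\begin{proof}[Proof of Theorem \ref{th:B}]
Write $\mu=\mu_B$, take $b=2$, and put
$$
\lambda:=\frac{1-\alpha}4,\qquad\gamma:=\frac\lambda3\min\Bigl\{1,\frac t4\Bigr\}.
$$
Condition (C1) holds almost surely by Kolmogorov's continuity theorem. Let $I,J,J'$ be $r$-cubes with $\dist(J,J')\le r^{1-\gamma}$. We claim that for every even integer $p\ge2$,
\begin{equation}\label{eq:moments}
\E\,\mu(I\times J)^p\lesssim r^{sp},\qquad\E\bigl(\mu(I\times J)-\mu(I\times J')\bigr)^p\lesssim r^{(s+3\gamma)p}.
\end{equation}
Here and below the implicit constants may depend on $p$.

Let $x_1,\dots,x_p\in I$ be distinct and nonzero, let $x_0=0$, and put
$$
\delta_i:=\min_{0\le j<i}|x_i-x_j|,\qquad\delta_i^*:=\min_{0\le j\le p,\ j\ne i}|x_i-x_j|.
$$
Let $\Gamma$ be the covariance matrix of $B_1(x_1),\dots,B_1(x_p)$. Its determinant is the product of the successive conditional variances, and $1/(\Gamma^{-1})_{ii}$ is the variance of $B_1(x_i)$ given all the other values. So by Theorem \ref{th:Pitt},
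\begin{equation}\label{eq:Gamma}
\det\Gamma\gtrsim\prod_i\delta_i^{2\alpha},\qquad(\Gamma^{-1})_{ii}\lesssim(\delta_i^*)^{-2\alpha}.
\end{equation}
Put $\ell=r^{1+\lambda}$. Since $t=N-\alpha d>0$, for fixed $x_1,\dots,x_{i-1}$ we have
\begin{equation}\label{eq:integrals}
\int_I\delta_i^{-\alpha d}\,dx_i\lesssim r^t,\qquad\int_{\{\delta_i<2\ell\}}\delta_i^{-\alpha d}\,dx_i\lesssim r^{t+\lambda t}.
\end{equation}
Bounding the Gaussian density by its maximum shows that the probability that all $B(x_i)$ lie in $J$ is $\lesssim r^{dp}\prod_i\delta_i^{-\alpha d}$. Integration in the order $x_p,\dots,x_1$ proves the first estimate in \eqref{eq:moments}.

For the second, let $\psi=\mathbf 1_J-\mathbf 1_{J'}$. The moment in question is the integral over $I^p$ of $\E\prod_i\psi(B(x_i))$, and $|\widehat\psi(\xi)|\lesssim r^d\min\{1,r^{1-\gamma}|\xi|\}$. Let $S=\{i:\delta_i^*\ge\ell\}$. Parseval's identity gives
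$$
\Bigl|\E\prod_i\psi(B(x_i))\Bigr|\lesssim r^{dp}\int_{\R^{dp}}\prod_{i\in S}\bigl(r^{1-\gamma}|\xi_i|\bigr)\exp\Bigl(-\frac12\sum_{i,j}\Gamma_{ij}\,\xi_i\cdot\xi_j\Bigr)d\xi.
$$
The exponential is a constant multiple of $(\det\Gamma)^{-d/2}$ times a Gaussian density, under which the coordinates of $\xi_i$ have variance $(\Gamma^{-1})_{ii}$. We apply H\"older's inequality, \eqref{eq:Gamma}, and the bound $r^{1-\gamma}\ell^{-\alpha}\le r^{2\lambda}$ to obtain
$$
\Bigl|\E\prod_i\psi(B(x_i))\Bigr|\lesssim r^{dp}\,r^{2\lambda\#S}\prod_i\delta_i^{-\alpha d}.
$$
By \eqref{eq:integrals}, the configurations with $\#S\ge p/2$ contribute $\lesssim r^{(s+\lambda)p}$.

Suppose instead that $\#S<p/2$, and let $G=\{i:\delta_i<2\ell\}$. For each $i\notin S\cup G$ there is $j>i$ with $|x_i-x_j|<\ell$, and then $j\in G$. Two such indices $i<i'$ cannot share the same $j$, since otherwise $i'\in G$. Hence $p-\#S\le2\#G$, and so $\#G>p/4$. Summing over the possible sets $G$ and using \eqref{eq:integrals}, we see that these configurations contribute $\lesssim r^{(s+\lambda t/4)p}$. This proves \eqref{eq:moments}.

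Fix $\eps>0$. Since $p$ is arbitrary, Markov's inequality shows that each of the events
$$
\mu(I\times J)>r^{s-\eps},\qquad|\mu(I\times J)-\mu(I\times J')|>r^{s+2\gamma}
$$
has probability $O(r^k)$ for every $k$. The number of triples $I,J,J'$ with $J,J'\subset[-1/r,1/r]^d$ is polynomial in $1/r$, and $B$ is almost surely bounded on $[0,1]^N$. By the Borel--Cantelli lemma, almost surely none of these events occurs once $r$ is small. Taking $\eps$ along a sequence tending to $0$ gives (C2). Moreover, if $\mu(I\times J)\ge r^{s+\gamma}$, then $\mu(I\times J')\ge(1-r^\gamma)\mu(I\times J)$, which gives (C3). Theorem \ref{th:criterion} now applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ANSS} J. Aaronson, H. Nakada, O. Sarig and R. Solomyak, \emph{Invariant measures and asymptotics for some skew products}, Israel J. Math. 128 (2002).

\bibitem{Berman} S. M. Berman, \emph{Local nondeterminism and local times of Gaussian processes}, Indiana Univ. Math. J. 23 (1973).

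\bibitem{BHL} I. Binder, H. Hakobyan and W.-B. Li, \emph{Conformal dimension of the Brownian graph}, arXiv:2309.02350.

\bibitem{BT} C. J. Bishop and J. T. Tyson, \emph{Locally minimal sets for conformal dimension}, Ann. Acad. Sci. Fenn. Math. 26 (2001).

\bibitem{CG} E.-K. Chrontsios-Garitsis, \emph{On the Assouad dimension of Weierstrass function graphs}, arXiv:2608.11145.

\bibitem{CT} E.-K. Chrontsios-Garitsis and J. T. Tyson, \emph{On the Assouad spectrum of H\"older and Sobolev graphs}, arXiv:2309.07783.

\bibitem{Hardy} G. H. Hardy, \emph{Weierstrass's non-differentiable function}, Trans. Amer. Math. Soc. 17 (1916).

\bibitem{Lind} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. 163 (2006).

\bibitem{Liu} P. Liu, \emph{Hausdorff dimension of graphs of Weierstrass-type functions}, arXiv:2612.15169.

\bibitem{MT} J. M. Mackay and J. T. Tyson, \emph{Conformal dimension: theory and application}, University Lecture Series 54, Amer. Math. Soc., 2010.

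\bibitem{Pansu} P. Pansu, \emph{Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative}, Ann. Acad. Sci. Fenn. Ser. A I Math. 14 (1989).

\bibitem{Pitt} L. D. Pitt, \emph{Local times for Gaussian vector fields}, Indiana Univ. Math. J. 27 (1978).

\bibitem{Ratner} M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. 118 (1983).

\bibitem{RS} H. Ren and W. Shen, \emph{A dichotomy for the Weierstrass-type functions}, Invent. Math. 226 (2021).

\bibitem{Romney} M. Romney, \emph{Graphs that are not minimal for conformal dimension}, arXiv:2412.15016.

\bibitem{Sarig} O. Sarig, \emph{Invariant Radon measures for horocycle flows on Abelian covers}, Invent. Math. 157 (2004).

\bibitem{Shen} W. Shen, \emph{Hausdorff dimension of the graphs of the classical Weierstrass functions}, Math. Z. 289 (2018).

\bibitem{Tukia} P. Tukia, \emph{Hausdorff dimension and quasisymmetric mappings}, Math. Scand. 65 (1989).

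\bibitem{Tyson} J. T. Tyson, \emph{Sets of minimal Hausdorff dimension for quasiconformal maps}, Proc. Amer. Math. Soc. 128 (2000).

\bibitem{Xiao} Y. Xiao, \emph{H\"older conditions for the local times and the Hausdorff measure of the level sets of Gaussian random fields}, Probab. Theory Related Fields 109 (1997).

\end{thebibliography}

\end{document}
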